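\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\begin{document}
\title[Compressible Hall-MHD]{The compressible ideal Hall-MHD system below the sonic threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove short-time well-posedness of three-dimensional compressible Hall magnetohydrodynamics with neither viscosity nor resistivity. The data are smooth and may be large. We assume that the magnetic field lines can be straightened and that the current across the field is subsonic. The first condition holds for every rapidly decreasing perturbation of a nonzero uniform field which traps no field line. The constant in the second condition is optimal. The proof is an energy method based on a bounded gauge transform of a pullback bundle, which turns the Hall term into an operator with constant coefficients.
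\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega$ be either $\mathbb{R}^3$ or $\mathbb{T}^3=(\mathbb{R}/2\pi\mathbb{Z})^3$, and let $p\in C^\infty(0,\infty)$ satisfy $p'>0$. This paper concerns the initial value problem for compressible ideal Hall magnetohydrodynamics (Hall-MHD),
\begin{alignat}{2}
&\rho_t+\dv(\rho u)=0 &\quad&\text{in}\quad\mathbb{R}\times\Omega,\label{e:mass}\\
&u_t+u\cdot\nabla u+\nabla h(\rho)=\rho^{-1}\curl B\times B &&\text{in}\quad\mathbb{R}\times\Omega,\label{e:mom}\\
&B_t=\curl\{(u-\rho^{-1}\curl B)\times B\} &&\text{in}\quad\mathbb{R}\times\Omega,\label{e:ind}\\
&(\rho,u,B)(0,x)=(\rho_0,u_0,B_0)(x) &&\text{in}\quad\Omega,\label{e:data}
\end{alignat}
where $\rho>0$ is the density, $u$ is the velocity, $B$ is the magnetic field, $\dv B_0=0$, and $h'(\rho)=p'(\rho)/\rho$. Deleting $\rho^{-1}\curl B$ from \eqref{e:ind} gives ordinary ideal MHD, which is symmetric hyperbolic.

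The model goes back to Lighthill (\cite{Li}). See \cite{ADFL} for a derivation from kinetic and two-fluid equations. The equation \eqref{e:ind} says that the field is carried by the electrons, which drift relative to the ions with velocity $-\rho^{-1}\curl B$. This effect dominates at small scales, and it is central in the theory of fast magnetic reconnection. It makes \eqref{e:ind} a quasilinear dispersive equation of second order, with the nonelliptic dispersion relation $\pm\rho^{-1}(B\cdot\eta)|\eta|$.

The obstacle to solving \eqref{e:mass}--\eqref{e:data} is a loss of one derivative, and it has two sources. First, commuting $k$ derivatives with the Hall term leaves a term of order $k+1$ which has no sign. Second, a variation $r$ of the density produces in \eqref{e:ind} the term $\curl(r\rho^{-2}\curl B\times B)$. This is of first order in $r$, and nothing cancels it in the usual energy. The second loss is absent from incompressible models. It involves sound waves, which have no smoothing effect.

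With resistivity, the diffusion of $B$ absorbs the loss. See Chae, Degond and Liu (\cite{CDL}) for the incompressible system and Fan et al.\ (\cite{FAHNZ}) for the viscous compressible one. Without resistivity some hypothesis on $B_0$ is unavoidable, as the ill-posedness theorems of Chae and Weng (\cite{CW}) and Jeong and Oh (\cite{JO1}) show for incompressible flows. The closest positive result is due to Jeong and Oh (\cite{JO2}). They solved electron MHD, that is, \eqref{e:ind} with $u=0$ and $\rho=1$, by means of the local smoothing effect. They assume that $B_0$ has no zero, that $B_0-e_3$ lies in an $\ell^1$-summable version of $H^s(\mathbb{R}^3)$ with $s>7/2$, and that no bicharacteristic of $(B_0\cdot\eta)|\eta|$ is trapped. They also announced an extension to incompressible Hall-MHD. Besse and Cheverry (\cite{BC}) solved a compressible system with electron inertia and bulk viscosity, and their method needs both. To our knowledge, no existence theorem for \eqref{e:mass}--\eqref{e:data} without symmetry is in the literature, even for small perturbations of a uniform state. Our aim is to prove one for large data, and to determine how strong the current may be.

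We fix some notation. Set $H^\infty=\bigcap_lH^l(\Omega)$, and let $\mathscr{B}^\infty$ be the set of smooth functions which are bounded together with all their derivatives. For a map $Y$ we write $(\nabla Y)_{ij}=\partial_jY_i$. Constants $\bar\rho>0$ and $\bar B\in\mathbb{R}^3$ are fixed throughout. A \emph{smooth solution} on a compact interval $I$ is a solution with $(\rho-\bar\rho,u,B-\bar B)\in C^\infty(I;H^\infty)$ and $\inf\rho>0$.

We call $B_0$ \emph{rectifiable} if there are an orientation preserving diffeomorphism $Y_0$ of $\Omega$, a constant unit vector $e$ and a function $\beta>0$ such that
$$
(\nabla Y_0)B_0=\beta e,\qquad (\nabla Y_0)^{\pm1},\ \beta^{\pm1}\in\mathscr{B}^\infty.
$$
Then $\inf|B_0|>0$, and we can define the Mach number of the drift across the field,
$$
\mathcal{M}=\sup_\Omega\frac{|\curl B_0\times B_0|}{\rho_0\sqrt{p'(\rho_0)}\,|B_0|}.
$$
When $\mathcal{M}<1$, let $K_m$ be an upper bound for $1/(1-\mathcal{M})$, for $\sup\rho_0^{\pm1}$, for the $H^m$-norm of $(\rho_0-\bar\rho,u_0,B_0-\bar B)$, and for the $W^{m,\infty}$-norms of $(\nabla Y_0)^{\pm1}$ and $\beta^{\pm1}$.

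Our first theorem gives well-posedness below the sonic threshold.

\begin{theorem}\label{t:main}
Let $(\rho_0-\bar\rho,u_0,B_0-\bar B)\in H^\infty$, $\inf\rho_0>0$ and $\dv B_0=0$. Suppose that $B_0$ is rectifiable and $\mathcal{M}<1$. Then there is $T>0$ such that \eqref{e:mass}--\eqref{e:data} has a unique smooth solution on $[-T,T]$. Moreover:
\begin{itemize}
\item[(i)] $1/T$ is bounded in terms of $K_m$ for one fixed $m$. For each $l$, the $H^l$-norm of $(\rho-\bar\rho,u,B-\bar B)$ on $[-T,T]$ is bounded in terms of $K_m$ for some $m=m(l)$.
\item[(ii)] If $Z$ is the difference of two such solutions, then on their common interval
$$
\|Z(t)\|_{L^2}\leqslant C\|Z(0)\|_{H^1},\qquad \|Z(t)\|_{H^l}\leqslant C\|Z(0)\|_{H^1}^\alpha
$$
for every $l$ and $\alpha\in(0,1)$. Here $C$ is bounded in terms of $K_m$ of the two data, for some $m=m(l,\alpha)$.
\end{itemize}
\end{theorem}

The second theorem shows that the number $1$ cannot be replaced by a larger one.

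\begin{theorem}\label{t:sharp}
For every $M>1$ there is a smooth solution $(\rho,u,B)$ on some $[0,T_1]\times\mathbb{T}^3$, with $B_0$ rectifiable and $\mathcal{M}=M$, which has the following property. Given $T\in(0,T_1]$, $m\in\mathbb{N}$, $\alpha>1/2$ and $C_0>0$, there are smooth $v_0$, arbitrarily small in $H^m$, such that no smooth solution $(\rho',u',B')$ on $[0,T]$ with data $(\rho_0,u_0+v_0,B_0)$ satisfies
\begin{equation}\label{e:holder}
\sup_{0\leqslant t\leqslant T}\|(\rho'-\rho,u'-u,B'-B)(t)\|_{H^3}\leqslant C_0\|v_0\|_{H^m}^\alpha.
\end{equation}
\end{theorem}

On $\mathbb{R}^3$, rectifiability follows from a qualitative condition on the field lines.

\begin{proposition}\label{t:rect}
Let $B_0-e_3\in H^\infty(\mathbb{R}^3)$ and $\dv B_0=0$. Suppose that
$$
\int_{\mathbb{R}}\sup_{x_1,x_2}|\nabla^jB_0(x)|\,dx_3<\infty,\qquad j=1,2,\dotsc,
$$
and that every integral curve of $B_0$ is unbounded both forward and backward. Then $B_0$ is rectifiable.
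\end{proposition}

Some remarks are in order. Theorem~\ref{t:main} puts no restriction on the size of $u_0$ or of the current along the field. It covers all small Schwartz perturbations of $(\bar\rho,0,e_3)$. On $\mathbb{T}^3$, examples of rectifiable fields are $\beta e$ with $e\cdot\nabla\beta=0$, and their pullbacks as two-forms by diffeomorphisms. The bounds in (i) lose derivatives, and we do not prove well-posedness in a fixed Sobolev space. Theorem~\ref{t:sharp} does not assert that every supersonic state is unstable.

Our method resembles an idea of Chihara and Onodera (\cite{CO}). They removed a loss of one derivative in a fourth-order flow of curves by a bounded gauge transform of the pullback bundle, built from the integral of the offending coefficient along the line. They point out for their model equation that a gauge can either cancel the bad term exactly or produce a smoothing effect, and they choose the latter. Our gauge does the former, and is obtained by integrating $\nabla B$ along the magnetic field lines. It gives the Hall operator constant coefficients, which removes the first loss. For the second loss we use the Hessian of the energy in a frame moving across the field with the electrons. This is positive when the drift is subsonic. It leaves a term containing the vorticity, which we control by a second gauge transform.

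Several other ingredients have precedents. Coordinates adapted to the field lines were used for ordinary MHD by Lin, Xu and Zhang (\cite{LXZ}). The transport of $B+\curl u$ and the Hamiltonian structure of Hall-MHD are classical (\cite{Ho}). Luk and Speck (\cite{LS}) showed that in compressible Euler flow the vorticity can be as smooth as the density. Our Nash--Moser scheme is that of Saint Raymond (\cite{SR}), and Theorem~\ref{t:sharp} uses the method of Lax and Mizohata (\cite{La}, \cite{Mi}).

Section~\ref{s:linear} presents the gauge transform for a linear system. In Section~\ref{s:lines} we prove Proposition~\ref{t:rect} and rewrite the equations. Section~\ref{s:tame} contains the energy estimates. We construct the solution in Section~\ref{s:exist} and finish the proof of Theorem~\ref{t:main} in Section~\ref{s:unique}. Theorem~\ref{t:sharp} is proved in Section~\ref{s:sharp}.

\section{A Linear System with a Hall Term}\label{s:linear}
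Fix $T_0\in(0,1]$ and set $Q=[0,T_0]\times\Omega$. From now on $\partial_0=\partial_t$, and $\partial^\alpha$ denotes derivatives in both $t$ and $x$. Let $\mathscr{E}$ be the space of vector-valued $f\in C^\infty([0,T_0];H^\infty)$ which vanish to infinite order at $t=0$. Write $\|f\|_k$ for the norm of $H^k(Q)$. Since $f$ extends by zero to $t<0$, the Sobolev and interpolation inequalities hold in $\mathscr{E}$ uniformly in $T_0$.

Let numbers $\mu_k\geqslant1$, $k=0,1,\dotsc$, be given. We call a smooth function $c$ on $Q$ a \emph{coefficient} if
$$
|\partial^\alpha c|\leqslant C_k\mu_k^{|\alpha|}\qquad(|\alpha|\leqslant k,\ k=0,1,\dotsc).
$$
The constants below depend on such bounds, but never on $\mu_k$. Sums, products and smooth functions of coefficients are coefficients. Set
$$
[f]_k(t)^2=\sum_{|\alpha|\leqslant k}\mu_k^{-2|\alpha|}\|\partial^\alpha f(t)\|_{L^2}^2 .
$$
By interpolation,
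\begin{equation}\label{e:norms}
\|f\|_k\leqslant\mu_k^k\Bigl(\int_0^{T_0}[f]_k^2\,dt\Bigr)^{1/2}\leqslant C_k(\|f\|_k+\mu_k^k\|f\|_0),\qquad f\in\mathscr{E}.
\end{equation}
An \emph{operator of order zero} is a finite sum of products of coefficients and $L^2$-bounded Fourier multipliers in $x$. Such an operator $\mathscr{K}$ satisfies $[\mathscr{K}f]_k\leqslant C_k[f]_k$ by the Leibniz rule.

Consider the following system for $V=(V',b)$, where $b$ has three components:
\begin{equation}\label{e:lin}
\sum_{j=0}^3A_j\partial_jV+(0,\mathscr{H}b)=\mathscr{K}V+F,\qquad \mathscr{H}b=\curl(\curl b\times G).
\end{equation}
Here the $A_j$ are real symmetric matrices, $A_0$ is uniformly positive, and $\mathscr{K}$ is of order zero. The operator $\mathscr{H}$ is skew-adjoint, because
\begin{equation}\label{e:form}
\int\mathscr{H}b\cdot b'\,dx=\int\det(\curl b,G,\curl b')\,dx.
\end{equation}
Hence, if the $A_j$ have bounded first derivatives, every solution in $C^1([0,T_0];H^\infty)$ satisfies
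\begin{equation}\label{e:L2}
\frac{d}{dt}\int A_0V\cdot V\,dx\leqslant C(\|V\|_{L^2}^2+\|F\|_{L^2}^2).
\end{equation}
The next proposition extends this to derivatives.

\begin{proposition}\label{t:lin}
Suppose that there are orientation preserving diffeomorphisms $Y(t,\cdot)$ of $\Omega$, a constant unit vector $e$ and a function $\theta>0$ with $(\nabla Y)G=\theta e$. Suppose that $A_j$, $Y_t$, $(\nabla Y)^{\pm1}$, $\theta^{\pm1}$ and their derivatives up to order two are coefficients. Then for each $F\in\mathscr{E}$ the system \eqref{e:lin} has a unique solution $V\in\mathscr{E}$, and
\begin{equation}\label{e:est}
[V]_k(t)^2\leqslant C_k\int_0^t[F]_k(s)^2\,ds,\qquad k=0,1,\dotsc.
\end{equation}
The same holds for a system without the component $b$.
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{e:L2}. For existence, assume first that $\mathscr{K}=0$. Put $y=Y(t,x)$, and introduce the gauge transform
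\begin{equation}\label{e:gauge}
V(t,x)=\Gamma(t,x)\tilde V(t,y),\qquad
\Gamma=\begin{pmatrix}I&0\\0&\theta^{-1/2}(\nabla Y)^T\end{pmatrix}.
\end{equation}
Its lower block identifies the pullback bundle $Y^{-1}T^*\Omega$ with $T^*\Omega$. The coordinate vector fields of $(t,y)$ and of $(t,x)$ are combinations of each other, and the factors are coefficients. So the notion of a coefficient is the same in both coordinates, and $[V]_k$ is equivalent to $[\tilde V]_k$.

Multiply \eqref{e:lin} by $(\det\nabla Y)^{-1}\Gamma^T$. The first order part remains symmetric, and the matrix in front of $\partial_t$ remains positive. For the Hall term we use \eqref{e:form}. If $b=(\nabla Y)^TH(Y)$, then
$$
\curl b=(\det\nabla Y)(\nabla Y)^{-1}\curl_yH.
$$
We also have $G=\theta(\nabla Y)^{-1}e$ and $dy=\det\nabla Y\,dx$. With $H=\theta^{-1/2}\tilde b$ and $\ell=\nabla_y\log\theta^{-1/2}$, we obtain
\begin{align*}
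\int\mathscr{H}b\cdot b'\,dx&=\int\theta\det(\curl_yH,e,\curl_yH')\,dy\\
&=\int\det(\curl_y\tilde b+\ell\times\tilde b,\ e,\ \curl_y\tilde b'+\ell\times\tilde b')\,dy.
\end{align*}
The part without $\ell$ is the bilinear form of $\mathscr{H}_0=(e\cdot\nabla_y)\curl_y$. The rest is the form of a skew-adjoint operator of order one, and the leading matrices of such an operator are symmetric. Thus \eqref{e:lin} becomes
\begin{equation}\label{e:lin2}
\sum_{j=0}^3\tilde A_j\partial_j\tilde V+\tilde C\tilde V+(0,\mathscr{H}_0\tilde b)=\tilde F.
\end{equation}
The $\tilde A_j$ are symmetric, and $\tilde A_j$, $\partial_i\tilde A_j$, $\tilde C$ are coefficients.

Replace $\mathscr{H}_0$ by $P_\varepsilon\mathscr{H}_0$, where $P_\varepsilon$ is the projection to spatial frequencies at most $1/\varepsilon$. This operator is bounded on every $H^l$. Friedrichs' theory of linear symmetric hyperbolic systems and Picard iteration give a solution $\tilde V^\varepsilon\in\mathscr{E}$.

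Apply $\mu_k^{-|\alpha|}\partial^\alpha$ with $|\alpha|\leqslant k$ to the regularized equation, without dividing by $\tilde A_0$. The operator $P_\varepsilon\mathscr{H}_0$ commutes with $\partial^\alpha$ and is skew-adjoint. The commutator with $\tilde A_j\partial_j$ consists of the terms
$$
\mu_k^{-|\alpha|}(\partial^\gamma\tilde A_j)\,\partial^{\alpha-\gamma}\partial_j\tilde V^\varepsilon,\qquad 0<\gamma\leqslant\alpha,\quad 0\leqslant j\leqslant3.
$$
Since $|\partial^\gamma\tilde A_j|\leqslant C_k\mu_k^{|\gamma|-1}$, their $L^2$-norms are at most $C_k[\tilde V^\varepsilon]_k$. The term with $\tilde C$ obeys the same bound. Therefore
$$
\frac{d}{dt}\sum_{|\alpha|\leqslant k}\mu_k^{-2|\alpha|}\int\tilde A_0\partial^\alpha\tilde V^\varepsilon\cdot\partial^\alpha\tilde V^\varepsilon\,dy
\leqslant C_k([\tilde V^\varepsilon]_k^2+[\tilde F]_k^2).
$$
The sum vanishes at $t=0$, so Gronwall's inequality gives \eqref{e:est} uniformly in $\varepsilon$. A weak limit as $\varepsilon\downarrow0$ solves \eqref{e:lin2}, belongs to $\mathscr{E}$, and satisfies \eqref{e:est}.

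Let $\mathscr{S}$ be the solution operator just constructed. For general $\mathscr{K}$, set $V=\sum_{j\geqslant0}(\mathscr{S}\mathscr{K})^j\mathscr{S}F$. By induction,
$$
[(\mathscr{S}\mathscr{K})^j\mathscr{S}F]_k(t)^2\leqslant\frac{C_k^{j+1}t^j}{j!}\int_0^t[F]_k^2\,ds.
$$
So the series converges in $\mathscr{E}$, and its sum satisfies \eqref{e:lin} and \eqref{e:est}.
\end{proof}

\section{Straightening the Field Lines}\label{s:lines}
We first show that integrability along the field lines makes the gauge bounded.

\begin{proof}[Proof of Proposition~\ref{t:rect}]
Write $x=(x',x_3)$. Choose $R$ so that $|B_0-e_3|\leqslant1/2$ wherever $|x'|\geqslant R$ or $|x_3|\geqslant R$. There an integral curve satisfies $\dot x_3\geqslant1/2$ and $|\dot x'|\leqslant1/2$. Hence it can enter the slab $\Sigma=\{|x_3|\leqslant R\}$ only through the bottom, it can leave only through the top, and it never returns.

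A curve through a point of $\Sigma$ with $|x'|\geqslant3R$ reaches the top and the bottom within time $4R$. A curve through a point of the compact set $\Sigma\cap\{|x'|\leqslant3R\}$ leaves this set in both directions by assumption, so it also leaves $\Sigma$. By compactness and continuity of the flow, the time spent in $\Sigma$ is bounded uniformly. In particular each curve meets the plane $x_3=-R$ exactly once.

Define $X$ by $\partial_3X=B_0(X)$ and $X(y',0)=(y',-R)$. It is a bijection of $\mathbb{R}^3$. By Liouville's formula, $\det\nabla X=e_3\cdot B_0(y',-R)\in[1/2,3/2]$. Using $x_3$ as the parameter outside $\Sigma$, we get
$$
\sup_{y'}\int_{\mathbb{R}}|\nabla^jB_0|(X(y',y_3))\,dy_3<\infty,\qquad j\geqslant1.
$$
Apply Gronwall's inequality to $\partial_3\nabla X=\nabla B_0(X)\nabla X$, and then inductively to the derivatives of this equation in $y'$. The derivatives in $y_3$ are given by the equation itself. It follows that $\nabla X\in\mathscr{B}^\infty$. Thus $Y_0=X^{-1}$, $e=e_3$ and $\beta=1$ have the required properties.
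\end{proof}

Now take data as in Theorem~\ref{t:main}. Through Section~\ref{s:unique}, each constant attached to these data is bounded in terms of $K_m$ for some finite $m$. The system is invariant under $(t,u,B)\mapsto(-t,-u,-B)$, so we consider only $t\geqslant0$.

We choose unknowns for which the field is automatically rectifiable. For a vector field $\xi(t,x)$ with $|\nabla\xi|\leqslant1/2$, the map $\Xi=x+\xi$ is a diffeomorphism of $\Omega$. Define
$$
B=\det(\nabla\Xi)\,(\nabla\Xi)^{-1}B_0(\Xi),\qquad w=-(\nabla\Xi)^{-1}\xi_t,\qquad Y=Y_0(\Xi).
$$
Denote the Lie derivative of two-forms by
$$
\mathscr{L}_wb=w\cdot\nabla b-b\cdot\nabla w+b\dv w=-\curl(w\times b)+w\dv b.
$$
The field $B$ is the pullback by $\Xi$ of the closed two-form $B_0$, and $\partial_t+w\cdot\nabla$ annihilates $\Xi$. Hence
\begin{equation}\label{e:frozen}
\dv B=0,\qquad B_t+\mathscr{L}_wB=0,\qquad(\nabla Y)B=\det(\nabla\Xi)\,\beta(\Xi)\,e.
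\end{equation}

Let a dot denote the derivative with respect to a parameter on which $\xi$ depends, and put $\zeta=-(\nabla\Xi)^{-1}\dot\xi$. The vector field given by this derivative plus $\zeta\cdot\nabla$ annihilates $\Xi$. So does its commutator with $\partial_t+w\cdot\nabla$. This and \eqref{e:frozen} give
\begin{equation}\label{e:var}
\dot w=\zeta_t+w\cdot\nabla\zeta-\zeta\cdot\nabla w,\qquad \dot B_t+\mathscr{L}_w\dot B=\curl(\dot w\times B).
\end{equation}

Set $\kappa=|B_0|^{-2}B_0\cdot\curl B_0\in H^\infty$. For $U=(\rho,u,\xi)$, put $a=u-w$ and
$$
\Phi(U)=\begin{pmatrix}\rho_t+\dv(\rho u)\\ u_t+u\cdot\nabla u+\nabla h(\rho)-a\times B\\ \curl B-\kappa B-\rho a\end{pmatrix}.
$$
If $\Phi(U)=0$, then $a\times B=\rho^{-1}\curl B\times B$. By \eqref{e:frozen}, $(\rho,u,B)$ then solves \eqref{e:mass}--\eqref{e:ind}. So it suffices to solve $\Phi(U)=0$ with $U(0)=U_0=(\rho_0,u_0,0)$.

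The equation $\Phi(U)=0$ can be solved for $U_t$. It therefore determines formal time derivatives $U_j\in H^\infty$, $j\geqslant1$, at $t=0$. Take a smooth $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and set
$$
\bar U=U_0+\sum_{j\geqslant1}\chi(t/\varepsilon_j)\frac{t^j}{j!}U_j.
$$
Here $\varepsilon_j$ is chosen, in terms of a bound for $\|U_j\|_{H^j}$, so that the $j$-th term has norm at most $2^{-j}$ in $H^{j-1}([0,1]\times\Omega)$. Each Sobolev norm of $\bar U-(\bar\rho,0,0)$ is then bounded in terms of some $K_m$, and $\Phi(\bar U)$ vanishes to infinite order at $t=0$.

At $t=0$, the vector $\rho a$ is the part of $\curl B_0$ orthogonal to $B_0$. Thus $|a|^2\leqslant\mathcal{M}^2p'(\rho)$ there. We can fix $T_0,\delta,c_0\in(0,1)$ so that
\begin{equation}\label{e:adm}
\rho\geqslant c_0,\qquad|\nabla\xi|\leqslant1/2,\qquad|a|^2\leqslant(1-c_0)p'(\rho)\qquad\text{on }Q
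\end{equation}
for every $U=\bar U+z$ with $z$ in the ball $\mathscr{U}=\{z\in\mathscr{E}:\|z\|_{18}\leqslant\delta\}$. For such $z$ we have $\Phi(\bar U+z)\in\mathscr{E}$.

\section{Tame Energy Estimates}\label{s:tame}
In this section we invert the derivative of $\Phi$.

\begin{lemma}\label{t:inv}
For $z\in\mathscr{U}$, the operator $\Phi'(\bar U+z)$ has a linear right inverse $\mathscr{R}(z):\mathscr{E}\to\mathscr{E}$ such that
$$
\|\mathscr{R}(z)f\|_k\leqslant C_k(\|f\|_{k+2}+\|z\|_{k+9}\|f\|_2),\qquad k=0,1,\dotsc.
$$
\end{lemma}

\begin{proof}
Put $U=\bar U+z$, $\mu_0=1$, and $\mu_k=(1+\|z\|_{k+8})^{1/k}$ for $k\geqslant1$. Interpolation gives $\|z\|_{j+8}\leqslant C_k\mu_k^j$ for $0\leqslant j\leqslant k$. Since $H^3(Q)\subset L^\infty(Q)$, the derivatives of $U$ up to order five are coefficients. So are all derivatives of $\kappa$, and all derivatives of $B_0$, $(\nabla Y_0)^{\pm1}$, $\beta^{\pm1}$ evaluated at $\Xi$. Every factor below is a smooth function of these quantities.

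\emph{Step 1. A symmetric system.} For $Z=(r,v,b)$, set
\begin{gather*}
n=\rho v+ra,\qquad \pi=h'(\rho)r+a\cdot v,\qquad W=B+\curl u,\\
E=\rho^{-1}(n-\curl b)\times B,\qquad q_0=\rho^{-1}(n-\curl b+\kappa b).
\end{gather*}
Given $g=(g_1,g_2,g_3)$, consider
\begin{align}
&r_t+\dv(rw+n)=g_1,\label{e:r}\\
&v_t+\nabla(w\cdot v+\pi)+\curl v\times w+q_0\times B+\omega\times a+W\times v=g_2,\label{e:v}\\
&b_t+\mathscr{L}_{w-\kappa B/\rho}\,b-\curl E=\curl g_3,\label{e:b}
\end{align}
where $\omega$ is an additional unknown. When $\dv b=0$, the equation \eqref{e:b} reads
\begin{equation}\label{e:b2}
b_t+\mathscr{L}_wb=\curl(q_0\times B+g_3).
\end{equation}
Recall that $u\cdot\nabla v+v\cdot\nabla u=\nabla(u\cdot v)+\curl v\times u+\curl u\times v$. So when $\omega=b+\curl v$, the equation \eqref{e:v} reads
\begin{equation}\label{e:v2}
v_t+u\cdot\nabla v+v\cdot\nabla u+\nabla(h'(\rho)r)-(v-q_0)\times B-a\times b=g_2.
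\end{equation}

Define
$$
S=\begin{pmatrix}h'(\rho)&a^T&0\\a&\rho I&0\\0&0&I\end{pmatrix},\qquad
\mathscr{J}(\pi,n,b)=(\dv n,\ \nabla\pi+E,\ -\curl E),
$$
so that $SZ=(\pi,n,b)$. Since $\rho h'=p'$, the matrix $S$ is uniformly positive by \eqref{e:adm}. This is the only use of the subsonic condition. The operator $\mathscr{J}$ is skew-adjoint, because
$$
\int\mathscr{J}(\pi,n,b)\cdot(\pi,n,b)\,dx=\int(n-\curl b)\cdot E\,dx=0.
$$
Use $\nabla(w\cdot v)+\curl v\times w=w\cdot\nabla v+(\nabla w)^Tv$ and $q_0\times B=E+\rho^{-1}\kappa b\times B$. Multiplied by $S$, the system \eqref{e:r}--\eqref{e:b} takes the form
\begin{equation}\label{e:sym}
SZ_t+S(w\cdot\nabla)Z-(0,0,\rho^{-1}\kappa B\cdot\nabla b)+S\mathscr{J}SZ=\mathscr{K}_1(Z,\omega)+S(g_1,g_2,\curl g_3),
\end{equation}
with $\mathscr{K}_1$ of order zero. Let $\mathscr{H}$ be as in \eqref{e:lin} with $G=B/\rho$. Then $S\mathscr{J}S$ is the sum of $Z\mapsto(0,0,\mathscr{H}b)$ and a skew-adjoint operator of order one. Hence the left side of \eqref{e:sym} has the structure in \eqref{e:lin}, up to terms of order zero.

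\emph{Step 2. A gauge transform for the vorticity.} Set $\Lambda=1-\Delta$. We complete the system by
\begin{equation}\label{e:om}
\omega_t+\mathscr{L}_u\omega=\curl(\hat v\times W+g_2+g_3),\qquad
\hat v=\Lambda^{-1}\{v-\nabla\dv v+\curl(\omega-b)\}.
\end{equation}
Note that
\begin{equation}\label{e:hat}
\hat v-v=\Lambda^{-1}\curl(\omega-b-\curl v).
\end{equation}
Define the operator $\mathscr{T}\sigma=\curl\{(\Lambda^{-1}\nabla\sigma)\times W\}$, which is of order zero. Then $\curl(\hat v\times W)$ equals $-\mathscr{T}\dv v$ plus terms of order zero in $(Z,\omega)$. So only $\dv v$ loses a derivative. With $D_t=\partial_t+u\cdot\nabla$, the equation \eqref{e:r} is equivalent to
$$
-\dv v=D_t(r/\rho)+\rho^{-1}(v\cdot\nabla\rho+r\dv u+r\rho^{-1}D_t\rho-g_1).
$$
The commutator $[D_t,\mathscr{T}]$ is of order zero. Indeed, $\mathscr{T}=P\Lambda^{-1}$ for a differential operator $P$ in $x$ of order two, and
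$$
[D_t,\mathscr{T}]=[D_t,P]\Lambda^{-1}-P\Lambda^{-1}[D_t,\Lambda]\Lambda^{-1},
$$
where $[D_t,P]$ and $[D_t,\Lambda]$ are differential operators in $x$ of order two. Set
$$
\tilde\omega=\omega-\mathscr{T}(r/\rho).
$$
In the presence of \eqref{e:r}, the equation \eqref{e:om} is then equivalent to
\begin{equation}\label{e:om2}
D_t\tilde\omega=\mathscr{K}_2(Z,\tilde\omega)-\mathscr{T}(g_1/\rho)+\curl(g_2+g_3),
\end{equation}
with $\mathscr{K}_2$ of order zero.

Now \eqref{e:om2} and \eqref{e:sym} form a system \eqref{e:lin} for $V=(\tilde\omega,r,v,b)$. Its source $F$ is an operator of order zero applied to $(g,\nabla g)$. By \eqref{e:frozen}, Proposition~\ref{t:lin} applies with $\theta=\rho^{-1}\det(\nabla\Xi)\beta(\Xi)$. For $g\in\mathscr{E}$, it gives a solution $V\in\mathscr{E}$, and \eqref{e:norms} yields
\begin{equation}\label{e:V}
\|V\|_k\leqslant C_k(\|g\|_{k+1}+\mu_k^k\|g\|_1).
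\end{equation}

\emph{Step 3. The constraints.} We have $\dv\mathscr{L}_wb=\dv(w\dv b)$ for any $w$. So \eqref{e:b} and \eqref{e:om} show that $\dv b$ and $\dv\omega$ solve homogeneous transport equations. Hence both vanish. Add the curl of \eqref{e:v} to \eqref{e:b2}. For $\omega'=b+\curl v$ we get
\begin{equation}\label{e:om3}
\omega'_t+\mathscr{L}_w\omega'+\mathscr{L}_a\omega=\curl(v\times W+g_2+g_3).
\end{equation}
Subtract this from \eqref{e:om} and use \eqref{e:hat}:
$$
(\partial_t+\mathscr{L}_w)(\omega-\omega')=\curl\{(\Lambda^{-1}\curl(\omega-\omega'))\times W\}.
$$
The right side is of order zero in $\omega-\omega'$. The $L^2$-estimate gives $\omega=\omega'$, so \eqref{e:v2} holds.

\emph{Step 4. The right inverse.} Given $f=(f_1,f_2,f_3)\in\mathscr{E}$, apply the above with
$$
g_1=f_1,\qquad g_3=\rho^{-1}f_3\times B,\qquad g_2=f_2-g_3,
$$
and put $q=q_0+f_3/\rho$. Solve $\zeta_t+w\cdot\nabla\zeta-\zeta\cdot\nabla w=q$ in $\mathscr{E}$ by Proposition~\ref{t:lin}. Define
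$$
\dot\xi=-(\nabla\Xi)\zeta,\qquad\mathscr{R}(z)f=(r,v,\dot\xi).
$$
By \eqref{e:var}, the corresponding variation of $w$ is $\dot w=q$. By \eqref{e:var} and \eqref{e:b2}, $\dot B$ and $b$ solve the same transport equation, so $\dot B=b$.

We check the three components of $\Phi'(U)\mathscr{R}(z)f$. The first is $r_t+\dv(ru+\rho v)=f_1$. The second is the left side of \eqref{e:v2} with $q$ in place of $q_0$, which equals $g_2+g_3=f_2$. The third is
$$
\curl b-\kappa b-ra-\rho(v-q)=\rho(q-q_0)=f_3.
$$

Finally, $(g,\nabla g)$ is an operator of order zero applied to $(f,\nabla f)$. So \eqref{e:V} also holds with $f$ in place of $g$, and in particular $\|V\|_1\leqslant C\|f\|_2$. Likewise $q$ is an operator of order zero applied to $(V,\nabla V,f)$. By \eqref{e:est} and \eqref{e:norms},
$$
\|\dot\xi\|_k\leqslant C_k\{\|V\|_{k+1}+\|f\|_k+\mu_k^k(\|V\|_1+\|f\|_0)\}\leqslant C_k(\|f\|_{k+2}+\|z\|_{k+9}\|f\|_2).
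$$
The components $r$ and $v$ of $V$ obey the same bound.
\end{proof}

\section{Construction of Solutions}\label{s:exist}
There are operators $\Pi_N:\mathscr{E}\to\mathscr{E}$, $N\geqslant1$, such that for $0\leqslant l\leqslant k$
$$
\|\Pi_Nz\|_k\leqslant C_kN^{k-l}\|z\|_l,\qquad\|z-\Pi_Nz\|_l\leqslant C_kN^{l-k}\|z\|_k.
$$
To obtain them, extend $z$ by zero to $t<0$, and beyond $t=T_0$ by Seeley's operator (\cite{Se}), which is bounded on every $H^k$. Cut off the space-time frequencies larger than $N$. Then subtract from the result the Seeley extension of its restriction to $t<0$. The last operation is bounded on every $H^k$ and fixes the functions supported in $t\geqslant0$.

The next lemma is a version of the theorem in \cite{SR}. We give the proof because we need the bounds on the solution.

\begin{lemma}\label{t:nm}
Let $d=9$ and $\Psi:\mathscr{U}\to\mathscr{E}$. Suppose that for each $z\in\mathscr{U}$ there are linear maps $\Psi'(z)$, $\mathscr{R}(z)$ of $\mathscr{E}$ with $\Psi'(z)\mathscr{R}(z)=I$. Suppose that for all $k$, all $f\in\mathscr{E}$ and all $v$ with $z+v\in\mathscr{U}$,
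\begin{gather*}
\|\Psi(z)\|_k\leqslant C_k(1+\|z\|_{k+d}),\qquad
\|\mathscr{R}(z)f\|_k\leqslant C_k(\|f\|_{k+d}+\|z\|_{k+d}\|f\|_d),\\
\|\Psi'(z)f\|_d\leqslant C_0\|f\|_{2d},\qquad
\|\Psi(z+v)-\Psi(z)-\Psi'(z)v\|_d\leqslant C_0\|v\|_{2d}^2.
\end{gather*}
If $\|\Psi(0)\|_d$ is small in terms of $\delta$ and finitely many $C_k$, then $\Psi(z)=0$ for some $z\in\mathscr{U}$. Each norm $\|z\|_m$ is bounded in terms of finitely many $C_k$.
\end{lemma}

\begin{proof}
Let $N_0\geqslant2$ and $N_{j+1}=N_j^{3/2}$. The constants below are independent of $N_0$ and $j$. Assume $\|\Psi(0)\|_d\leqslant N_0^{-1}$, and define
$$
z_0=0,\qquad v_j=-\mathscr{R}(z_j)\Psi(z_j),\qquad z_{j+1}=z_j+\Pi_{N_j}v_j.
$$
Suppose that $z_i\in\mathscr{U}$ and $\|\Psi(z_i)\|_d\leqslant N_i^{-1}$ for $i\leqslant j$. For these $i$,
$$
\|v_i\|_0\leqslant CN_i^{-1},\qquad\|v_i\|_k\leqslant C_k(1+\|z_i\|_{k+2d}),
$$
and so $1+\|z_{i+1}\|_{k+2d}\leqslant C_kN_i^{2d}(1+\|z_i\|_{k+2d})$. Since $\prod_{l<i}N_l\leqslant N_i^2$ and $C_k^i\leqslant C_k'N_i$, we get $\|v_i\|_k\leqslant C_kN_i^{4d+1}$. Interpolating with $k=10(4d+2)m$ gives
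\begin{equation}\label{e:vj}
\|v_i\|_m\leqslant C_mN_i^{-9/10}\qquad\text{for every }m.
\end{equation}
Hence $\|z_{j+1}\|_{2d}\leqslant C\sum_iN_i^{-9/10}\leqslant\delta$ if $N_0$ is large. Next, $\Psi(z_j)+\Psi'(z_j)v_j=0$, so
$$
\|\Psi(z_{j+1})\|_d\leqslant C\|v_j-\Pi_{N_j}v_j\|_{2d}+C\|v_j\|_{2d}^2\leqslant CN_j^{-9/5}\leqslant N_{j+1}^{-1}
$$
if $N_0$ is large. This closes the induction. By \eqref{e:vj}, $z_j$ converges in every norm to some $z\in\mathscr{U}$ with the stated bounds. The last two hypotheses give $\Psi(z)=0$.
\end{proof}

\begin{proof}[{\bf Proof of Existence}]
For $0<T\leqslant T_0$, set
$$
\Psi(z)=\Phi(\bar U+z)-\{1-\chi(t/T)\}\Phi(\bar U).
$$
Since $\Phi(\bar U)$ vanishes to infinite order at $t=0$, Taylor's formula gives $\|\Psi(0)\|_k\leqslant C_kT$.

The derivative $\Psi'(z)=\Phi'(\bar U+z)$ is a differential operator of order two. Its factors are coefficients in the sense of Section~\ref{s:tame}. So \eqref{e:norms} and
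$$
\Psi(z)=\Psi(0)+\int_0^1\Psi'(sz)z\,ds
$$
give the first hypothesis of Lemma~\ref{t:nm}. The second is Lemma~\ref{t:inv}. The last two follow from Taylor's formula, because $\bar U+z$ is bounded in $W^{11,\infty}(Q)$ for $z\in\mathscr{U}$ and $H^9(Q)$ is an algebra. All the constants are independent of $T$.

For small $T$ we obtain $z\in\mathscr{U}$ with $\Psi(z)=0$. Then $U=\bar U+z$ satisfies $\Phi(U)=0$ on $[0,T]$ and $U(0)=U_0$. This gives a smooth solution of \eqref{e:mass}--\eqref{e:data}. The choice of $T$ and the bound for each $\|z\|_m$ involve only finitely many constants, which proves (i).
\end{proof}

\section{Uniqueness and Continuous Dependence}\label{s:unique}
It remains to estimate the difference of two solutions.

\begin{proof}[{\bf Proof of Uniqueness and of (ii)}]
Let $(\rho,u,B)$ be the solution constructed above, and let $(\rho',u',B')$ be any smooth solution with $\dv B'=0$. Put $Z=(r,v,b)=(\rho'-\rho,u'-u,B'-B)$ and $\omega=b+\curl v$.

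Since $\curl B=\rho a+\kappa B$, the linearization of $\rho^{-1}\curl B\times B$ is
$$
\rho^{-1}(\curl b-\kappa b-ra)\times B+a\times b=(v-q_0)\times B+a\times b.
$$
So the linearization of $(u-\rho^{-1}\curl B)\times B$ is $q_0\times B+w\times b$. Hence $Z$ satisfies \eqref{e:r}, \eqref{e:v2} and \eqref{e:b2}, where $g$ is a Taylor remainder which is quadratic in $(Z,\nabla Z)$. As $H^2(\Omega)$ is an algebra,
\begin{equation}\label{e:rem}
\|g(t)\|_{H^2}\leqslant C\|Z(t)\|_{H^3}^2\leqslant C\|Z(t)\|_{H^6}\|Z(t)\|_{L^2}.
\end{equation}

Thus \eqref{e:r}--\eqref{e:b} hold. So does \eqref{e:om}, by \eqref{e:hat} and \eqref{e:om3}. Therefore $V=(\tilde\omega,r,v,b)$ solves \eqref{e:om2} and \eqref{e:sym}, with a source that satisfies $\|F\|_{L^2}\leqslant C\|V\|_{L^2}$. The constant depends on the $H^6$-norms of the two solutions and on $\inf\rho'$, besides the bounds for the first solution. Now \eqref{e:L2} and Gronwall's inequality give
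$$
\|Z(t)\|_{L^2}\leqslant\|V(t)\|_{L^2}\leqslant C\|V(0)\|_{L^2}\leqslant C\|Z(0)\|_{H^1}.
$$
This proves uniqueness and the first inequality in (ii). The second follows by interpolation with the bounds in (i).
\end{proof}

\section{Supersonic Currents}\label{s:sharp}
We finally show that the second loss of derivative is real when $\mathcal{M}>1$.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
\emph{Step 1. The reference solution.} Fix $\rho_*>1/(M^2-1)$, and put $c=\sqrt{p'(\rho_*)}$ and $a_*=Mc$. Consider
$$
P(s)=(s^2-c^2)\{(s+a_*)^2-\lambda^2\}-\rho_*\lambda^2(s+a_*)^2.
$$
As $\lambda\to\infty$, $-\lambda^{-2}P(s)$ tends locally uniformly to $s^2-c^2+\rho_*(s+a_*)^2$. This quadratic has discriminant $4c^2\{1-\rho_*(M^2-1)\}<0$. By Rouch\'e's theorem, $P$ has non-real roots for large $\lambda$. Fix such a $\lambda$, large enough that
$$
\int_{\rho_*}^{\rho_0(x_1)}\frac{d\varrho}{\varrho\sqrt{p'(\varrho)}}=-\frac{M}{\lambda}\sin x_1
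$$
defines a smooth positive function $\rho_0$. Put $u_0=0$ and $B_0=\lambda\rho_0e_3$. This field is rectifiable, with $Y_0$ the identity. We have $\rho_0^{-1}\curl B_0=M\sqrt{p'(\rho_0)}\cos x_1\,e_2$, so $\mathcal{M}=M$.

For $\rho=\rho(t,x_1)$, $u=u_1(t,x_1)e_1$ and $B=\lambda\rho e_3$, the system \eqref{e:mass}--\eqref{e:ind} reduces to one-dimensional gas dynamics with pressure $p+\lambda^2\rho^2/2$. This is symmetrizable hyperbolic, so it has a smooth solution with the above data on some $[0,T_1]$.

\emph{Step 2. One Fourier mode.} Let $Z=(r,v,b)$ be the difference between another smooth solution and this one. Suppose that $\eta=\sup_t\|Z(t)\|_{H^3}$ is small. As in Section~\ref{s:unique}, $Z$ satisfies \eqref{e:r}, \eqref{e:v2} and \eqref{e:b}, now with $\kappa=0$, $a=\rho^{-1}\curl B$ and $w=u-a$. Also $\|g\|_{H^2}\leqslant C\eta^2$. Here
$$
-\curl E=\lambda(e_3\dv n-\partial_3n+\partial_3\curl b),
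$$
so every second order term contains $\partial_3$. Let $k$ be a large integer, and let $\hat Z(t,x_1)$ be the coefficient of $e^{i(kx_2+x_3)}$ in $Z$. Then
$$
\hat Z_t+ikA\hat Z+A'\partial_1\hat Z+A''\hat Z=\hat g,\qquad\|\hat g(t)\|_{L^2}\leqslant C\eta^2,
$$
with smooth matrices $A,A',A''$ of $(t,x_1)$ that do not depend on $k$. The matrix $A_*=A(0,0)$ is
$$
A_*\begin{pmatrix}r\\v\\b\end{pmatrix}=\begin{pmatrix}\rho_*v_2\\(c^2r/\rho_*+\lambda b_3)e_2\\-a_*b+\lambda(\rho_*v_2+a_*r)e_3+i\lambda(b_3e_1-b_1e_3)\end{pmatrix}.
$$
The components $v_1,v_3,b_2$ decouple and give real eigenvalues. The block for $(r,v_2,b_1,b_3)$ has characteristic polynomial $P$.

Let $s$ be an eigenvalue with the largest imaginary part $\gamma>0$, and let $\ell\neq0$ be a row vector with $\ell A_*=s\ell$. We claim that $\ell_{v_2}\neq0$. Otherwise the columns $b_1$ and $b_3$ give
$$
(s+a_*)\ell_{b_1}=-i\lambda\ell_{b_3},\qquad(s+a_*)\ell_{b_3}=i\lambda\ell_{b_1}.
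$$
Since $s$ is not real, $\ell_{b_1}=\ell_{b_3}=0$. The column $r$ then gives $\ell_r=0$, so $\ell=0$. We may therefore take $\ell_{v_2}=1$.

\emph{Step 3. A test function.} Choose an integer $\nu>m$ with $2\alpha(\nu-m)\geqslant\nu+1$, and a real nonzero $\varphi\in C_0^\infty(-1,1)$. For a row vector $\psi(t,x_1)$,
\begin{equation}\label{e:dual}
\frac{d}{dt}\int\psi\hat Z\,dx_1=\int(\psi\hat g+\mathscr{D}\psi\,\hat Z)\,dx_1,\qquad
\mathscr{D}\psi=\psi_t-ik\psi A+\partial_1(\psi A')-\psi A''.
\end{equation}
Set $\varepsilon=k^{-1/2}$, $\sigma=kt$, $y=x_1/\varepsilon$ and $\sigma_*=\gamma^{-1}(\nu+1)\log k$. Taylor expansion of the matrices at the origin gives
$$
k^{-1}\mathscr{D}\psi\sim\psi_\sigma-i\psi A_*+\sum_{j\geqslant1}\varepsilon^jL_j\psi,
$$
where the $L_j$ are first order operators in $y$ with polynomial coefficients in $(\sigma,y)$. With $N=2\nu+4$, define $\psi=\sum_{j=0}^N\varepsilon^j\psi_j$ on $0\leqslant\sigma\leqslant\sigma_*$ by
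$$
\psi_0=e^{is(\sigma-\sigma_*)}\varphi(y)\ell,\qquad
\partial_\sigma\psi_j-i\psi_jA_*=-\sum_{l=1}^jL_l\psi_{j-l},\quad\psi_j(\sigma_*)=0\quad(j\geqslant1).
$$
We have $|e^{-i\tau A_*}|\leqslant C(1+\tau)^6e^{\gamma\tau}$ for $\tau\geqslant0$. By Duhamel's formula and induction, each $\psi_j$ is supported in $|y|\leqslant1$, and each of its $y$-derivatives is bounded by $C(\log k)^Ce^{\gamma(\sigma_*-\sigma)}$. Since $e^{\gamma\sigma_*}=k^{\nu+1}$, for large $k$ we get
$$
|\psi|\leqslant Ck^{\nu+1},\qquad\psi-\psi_0=o(k^{\nu+1}),\qquad
|\mathscr{D}\psi|\leqslant Ck^{\nu+2}\varepsilon^{N+1}(\log k)^C\leqslant1.
$$

\emph{Step 4. Conclusion.} Take
$$
v_0=k^{-\nu}\varphi(x_1/\varepsilon)\cos(kx_2+x_3)\,e_2,\qquad|x_1|\leqslant\pi.
$$
Then $\|v_0\|_{H^m}\leqslant Ck^{m-\nu}\to0$, and
$$
\Bigl|\int\psi\hat Z\,dx_1\Bigr|_{t=0}=k^{1/2}\Bigl(\frac12\int\varphi^2dy+o(1)\Bigr).
$$
Suppose that \eqref{e:holder} holds, so that $\eta\leqslant Ck^{-\alpha(\nu-m)}$. For large $k$ we have $\sigma_*/k\leqslant\min(T,1)$. Integrate \eqref{e:dual} over $[0,\sigma_*/k]$, and note that $\psi=\varphi\ell$ at the final time. We obtain
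$$
k^{1/2}\leqslant C(\eta+k^{\nu+1}\eta^2)\leqslant C,
$$
with $C$ independent of $k$. This is false for large $k$, so \eqref{e:holder} fails for all large $k$.
\end{proof}

\end{document}
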